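\documentclass[11pt,a4paper,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cB}{\mathcal B}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\supp}{supp}

\begin{document}
\title{Helly Coxeter groups and non-Helly mapping class groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a finitely generated Coxeter group is Helly if and only if all its irreducible affine parabolic subgroups have type $\widetilde A_1$, $\widetilde A_3$, $\widetilde B_n$, $\widetilde C_n$ or $\widetilde D_n$, and that every finitely generated Coxeter group is virtually Helly. In contrast, mapping class groups are not Helly in genus at least two, and not virtually Helly in genus at least three. Both results use a finiteness property of Gromov products which, together with coarse hyperconvexity, characterizes Helly groups. We also show that an amalgam of two Helly groups over an infinite cyclic subgroup need not be Helly.
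\end{abstract}
\maketitle

\section{Introduction}

\subsection{Motivations and main results}
A connected graph is \emph{Helly} when pairwise intersecting balls always have a common vertex. A group is \emph{Helly} when it acts geometrically on a locally finite Helly graph. These groups were introduced by Chalopin, Chepoi, Genevois, Hirai and Osajda \cite{CCGHO}. Their Theorem~1.1 lists classes of Helly groups, and their Problem~9.1 asks whether the list extends, perhaps up to finite index, to Coxeter groups and to mapping class groups. For Coxeter groups we answer both forms of the question.

\begin{theorem}\label{t:cox}
Let $(W,S)$ be a Coxeter system with $S$ finite.
\begin{enumerate}
\item $W$ is Helly if and only if every irreducible affine subset of $S$ has type $\widetilde A_1$, $\widetilde A_3$, $\widetilde B_n$, $\widetilde C_n$ or $\widetilde D_n$.
\item $W$ has a Helly subgroup of finite index.
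\end{enumerate}
\end{theorem}

By \cite[Theorem~1.2]{CCGHO}, a geometric action on a coarse Helly graph with stable intervals is enough to make a group Helly. The metrics we construct on Coxeter groups are not graph metrics, so we replace this criterion by an exact one. Write $(y|z)_o=\frac12(d(o,y)+d(o,z)-d(y,z))$. We say that an integer-valued metric space $Y$ has \emph{finite type} if, for every $o\in Y$ and every integer $R\ge0$, there are only finitely many distinct functions of the form
\[
z\mapsto\min\{(y|z)_o,R\},\qquad y\in Y .
\]

\begin{theorem}\label{t:crit}
A group is Helly if and only if it acts isometrically, with finite stabilizers and finitely many orbits, on a coarsely hyperconvex integer-valued metric space of finite type.
\end{theorem}

The necessity of finite type is also an obstruction. Let $\Sigma_{g,p}$ be the orientable surface of genus $g$ with $p\ge0$ punctures.

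\begin{theorem}\label{t:mcg}
If $g\ge2$, then $\Mod(\Sigma_{g,p})$ is not Helly. If $g\ge3$, then none of its finite index subgroups is Helly.
\end{theorem}

\subsection{Historical note and general context}
Coxeter groups with no irreducible affine parabolic subgroup of rank at least $3$ are cocompactly cubulated \cite{NR,CM05}, and hence Helly. Hoda \cite{Hoda} characterized the crystallographic Helly groups, which settles the affine case. Osajda and Valiunas \cite{OV} proved that a relatively hyperbolic group is Helly exactly when its peripheral subgroups are.

The closest work to Theorem~\ref{t:cox} is that of Cashen, Chu and Tao \cite{CCT}. They show that the diagram condition in (1) characterizes the hierarchically hyperbolic Coxeter groups, and that every Coxeter group is virtually hierarchically hyperbolic. By Haettel, Hoda and Petyt \cite{HHP}, this gives proper cobounded actions on injective spaces. Those spaces need not be locally compact, and a hierarchically hyperbolic group need not be Helly \cite{HV}. We do not use hierarchical hyperbolicity, but our projections to affine parabolic subgroups play the same role as those in \cite{CCT}, and the congruence subgroups used for (2) also appear there. Measuring distance by chains of thick walls is an idea of Petyt, Spriano and Zalloum \cite{PSZ}, developed for injective spaces by Petyt and Zalloum \cite{PZ}.

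Mapping class groups act properly and coboundedly on injective spaces \cite{HHP}, and braid groups are Helly \cite{HO}. In genus at least $3$, mapping class groups are not $\mathrm{CAT}(0)$, because Dehn twists do not virtually split off their centralizers \cite{KL,Bri}. We use the same homological fact. The new step is to produce homomorphisms on centralizers from an action on a Helly graph. Branching flats have been used earlier to obstruct cocompact cubulation \cite{HJP,Hae,MP}.

\subsection{Discussion of consequences}
Since $\mathrm{SL}_2(\Z)$ is hyperbolic, Theorem~\ref{t:mcg} shows that \emph{the mapping class group of a closed orientable surface is Helly if and only if the genus is at most one}. Theorem~\ref{t:cox} and \cite[Theorem~1.5]{CCT} show that a Coxeter group is Helly if and only if it is hierarchically hyperbolic. Our study of flats also answers the first question in \cite[Problem~9.2]{CCGHO}.

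\begin{corollary}\label{c:amalgam}
There is an amalgam of two Helly groups over an infinite cyclic subgroup that is not Helly.
\end{corollary}

\subsection{Organization of the article}
Section~\ref{s:prel} collects background. Theorem~\ref{t:crit} is proved in Section~\ref{s:type} and Theorem~\ref{t:cox} in Section~\ref{s:cox}. Section~\ref{s:flats} studies flats of maximal dimension and proves Corollary~\ref{c:amalgam}. Theorem~\ref{t:mcg} is proved in Section~\ref{s:mcg}. Section~\ref{s:final} states the cases that remain open.

\section{Preliminaries}\label{s:prel}

\subsection{Hulls}
We identify a graph with its vertex set. A metric space is \emph{coarsely hyperconvex} if there is a constant $K$ with the following property: whenever points $x_j$ and radii $r_j\ge0$ satisfy $d(x_i,x_j)\le r_i+r_j$ for all $i,j$, some point $x$ satisfies $d(x,x_j)\le r_j+K$ for all $j$.

For an integer-valued metric space $Y$, let $E^0(Y)$ be the set of functions $f\colon Y\to\Z$ such that
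\begin{equation}\label{e:extremal}
f(y)=\max_{z\in Y}\bigl(d(y,z)-f(z)\bigr)\quad\text{for all }y\in Y .
\end{equation}
With the supremum metric, $E^0(Y)$ is a Helly graph. The map $y\mapsto d(y,\cdot)$ embeds $Y$ isometrically, and $f(y)$ is the distance from $f$ to $y$. If $Y$ is coarsely hyperconvex, then it is coarsely dense in $E^0(Y)$. See \cite[Theorem~4.4, Proposition~3.12]{CCGHO}.

\subsection{Flats and displacement}
Let $\Gamma$ act geometrically on a Helly graph $G$, fix a vertex $o$, and put $\tau(\gamma)=\lim_k d(o,\gamma^ko)/k$. The injective hull $E\supset G$ is proper, $\Gamma$ acts on it geometrically, and it has a unique, hence equivariant, convex consistent reversible geodesic bicombing \cite[Theorems~3.13 and~6.3]{CCGHO}.

The flat torus theorem of Descombes and Lang \cite[Theorem~1.2]{DL} therefore applies. It says that a subgroup $A\cong\Z^m$ of $\Gamma$ acts by translations on an $m$-dimensional normed space isometrically embedded in $E$. Thus $\tau$ extends to a norm on $A_\R=A\otimes\R$, the space $(A_\R,\tau)$ embeds isometrically and $A$-equivariantly in $E$, and for some $K_A$ we have
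\begin{equation}\label{e:flat}
\tau(a)\le d(o,ao)\le\tau(a)+K_A\qquad(a\in A).
\end{equation}

\begin{lemma}\label{l:disp}
Let $\Omega\subset\Gamma$ be finite, let $D\ge0$, and put $E_D=\{x\in E: d(x,\gamma x)\le D\text{ for all }\gamma\in\Omega\}$.
\begin{enumerate}
\item The centralizer of $\Omega$ acts cocompactly on $E_D$.
\item If finitely many points $x_j\in E_D$ and radii $r_j\geq0$ satisfy $d(x_i,x_j)\le r_i+r_j$, then some $x\in E_D$ satisfies $d(x,x_j)\le r_j$ for all $j$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Fix a compact set whose translates cover $E$. If its translate by $k$ meets $E_D$, then properness leaves finitely many possibilities for the tuple $(k^{-1}\gamma k)_{\gamma\in\Omega}$. So $k$ lies in one of finitely many cosets of the centralizer.

(2) Consider the functions $f$ on $E$ with $f(x)+f(y)\ge d(x,y)$ for all $x,y$. Lang \cite[Proposition~3.1]{Lang} constructs a canonical map $p$ from these functions to $E$. It is $1$-Lipschitz, commutes with isometries, and satisfies $d(p(f),\cdot)\le f$. Take $f=\min_j(r_j+d(x_j,\cdot))$. Each $\gamma\in\Omega$ moves $f$ by at most $D$, so $x=p(f)$ works.
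\end{proof}

\section{Spaces of finite type}\label{s:type}

\begin{proposition}\label{p:type}
An integer-valued metric space $Y$ has finite type if and only if $E^0(Y)$ is locally finite. Every locally finite Helly graph has finite type.
\end{proposition}

\begin{proof}
Let $Y$ have finite type. We show that the ball of radius $R$ in $E^0(Y)$ about $o\in Y$ is finite. If $f(o)\le R$, then $u=d(o,\cdot)-f$ takes integer values in $[-R,R]$, and \eqref{e:extremal} reads
\[
-u(y)=\max_z\bigl(u(z)-2(y|z)_o\bigr).
\]
The left side is at least $-R$, so the maximum is unchanged when $(y|z)_o$ is replaced by $\min\{(y|z)_o,R+1\}$. Hence $u$ is constant on the classes of a finite partition of $Y$ that does not depend on $f$. There are finitely many such $u$.

Finite type passes to subspaces, so it remains to treat a locally finite Helly graph. For $v\in B_{R+1}(o)$ put
\[
t_v(y,z)=\tfrac12\bigl(d(y,o)-d(y,v)+d(z,o)-d(z,v)\bigr)\le(y|z)_o .
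\]
Suppose $(y|z)_o\le R$, and let $r=\lfloor(o|z)_y\rfloor$. The balls $B_r(y)$, $B_{d(y,z)-r}(z)$, $B_{R+1}(o)$ pairwise intersect, and a common vertex $v$ has $t_v(y,z)=(y|z)_o$. Suppose $(y|z)_o\ge R$. Then $B_{d(o,y)-R}(y)$, $B_{d(o,z)-R}(z)$, $B_R(o)$ pairwise intersect, and a common vertex has $t_v(y,z)\ge R$. Therefore
\[
\min\{(y|z)_o,R\}=\min\{\max_v t_v(y,z),R\}.
\]
The right side depends on $y$ only through the function $v\mapsto d(y,o)-d(y,v)$ on $B_{R+1}(o)$, for which there are finitely many possibilities.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:crit}]
A Helly group acts as required on its Helly graph. Conversely, suppose that $\Gamma$ acts on $Y$ as in the statement. Then $E^0(Y)$ is a locally finite Helly graph in which $Y$ is coarsely dense, so the induced action is geometric.
\end{proof}

A locally finite graph with stable intervals has a proper injective hull \cite[Theorem~1.1]{Lang}, and so has finite type. Thus Theorem~\ref{t:crit} contains \cite[Theorem~1.2]{CCGHO}.

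\section{Coxeter groups via Hellyfication}\label{s:cox}

\subsection{Walls and affine parabolic subgroups}
Let $W$ act on $V=\bigoplus_{s\in S}\R\alpha_s$ with the Tits form $\langle\cdot,\cdot\rangle$. Let $X\subset V^*$ be the interior of the Tits cone. It is open, convex and tiled by chambers. We identify $W$ with the orbit of a point interior to a chamber. Each root defines a wall of $X$ and two open half-spaces. Two distinct walls are disjoint or \emph{cross}, meaning that all four quadrants are non-empty. We use three known facts.

\begin{enumerate}
\item[(W1)] The form takes finitely many values on pairs of roots whose walls cross. Indeed, the two reflections generate a finite group, and finite subgroups of $W$ have bounded order.
\item[(W2)] The cube complex dual to the walls is finite dimensional and locally finite \cite{NR}. Hence, given $L$, every sufficiently large set of walls separating two elements of $W$ contains $L$ nested walls. Also, given $o\in W$, all but finitely many walls are separated from $o$ by $L$ nested walls.
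\item[(W3)] (Grid Lemma of Caprace and Przytycki \cite[Lemma~2.8]{CM13}.) There is a constant $N$ with the following property. Take two nested families of more than $2N+1$ walls, such that each wall of one crosses each wall of the other. Then either all their reflections lie in one irreducible affine parabolic subgroup of rank at least $3$, or, after $N$ walls are discarded at each end of both families, the reflections of one family commute with those of the other.
\end{enumerate}

A \emph{domain} is a subgroup $P=wW_Jw^{-1}$, where $J\subset S$ is irreducible affine and $|J|\ge3$. Let $J^\perp$ be the set of elements of $S\setminus J$ commuting with $J$. The set $J$ is determined by $P$, the centralizer of $P$ is $P^\perp=wW_{J^\perp}w^{-1}$, and the normalizer is $P\times P^\perp$ (see \cite{Kra} and \cite[Lemma~2.1]{CM13}). Domains $P,Q$ are \emph{orthogonal} if $Q\le P^\perp$. This relation is symmetric.

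Let $\delta_J$ be a positive combination of the $\alpha_s$, $s\in J$, spanning the radical of the form on their span $V_J$. Put
\[
V_P=wV_J,\qquad \delta_P=w\delta_J,\qquad R_P=wW_{J\cup J^\perp}\subset W .
\]
We have $\langle\delta_J,\alpha_s\rangle\le0$, with equality exactly for $s\in J\cup J^\perp$. Hence, for a root $\beta$, the following are equivalent: $\langle\beta,\delta_P\rangle=0$; the wall of $\beta$ is a wall of $P$ or of $P^\perp$; this wall separates two elements of $R_P$.

Induction on the length of $w$ shows that $w\delta_J$ has non-negative coefficients. So $\xi(\delta_P)>0$ for all $\xi\in X$, and we may define
\[
\pi_P\colon X\to\mathbb A_P=\{\eta\in V_P^*:\eta(\delta_P)=1\},\qquad \pi_P(\xi)=\xi|_{V_P}/\xi(\delta_P).
\]
The group $P$ acts on $\mathbb A_P$ as an affine reflection group, and its walls in $X$ are the preimages of its walls in $\mathbb A_P$. The map $\pi_P$ is surjective, $P$-equivariant and $P^\perp$-invariant. Preimages of half-spaces are convex.

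A \emph{frame} for $P$ is a set of functions $U_P=\{\pm x_i+k:k\in\Z\}$, where $x_1,\dots,x_n$ are affine coordinates on $\mathbb A_P$. The main result of this section is the following.

\begin{theorem}\label{t:frames}
Let $\Gamma\le W$ have finite index. If frames can be chosen $\Gamma$-equivariantly for all domains, then $\Gamma$ is Helly.
\end{theorem}

Fix such frames, and give $\mathbb A_P$ the $\ell_\infty$-metric of its frame. There are finitely many $\Gamma$-orbits of domains. Hence, uniformly in $P$, the distance between two points of $\mathbb A_P$ is comparable, up to an additive error, to the number of walls separating them.

\begin{lemma}\label{l:proj}
There is an integer $c\ge1$ such that the following sets have $\pi_P$-image of diameter at most $c$, for every domain $P$:
\begin{enumerate}
\item every chamber;
\item every half-space of a wall that is disjoint from $R_P$;
\item the set $R_Q$, and the set $\{\xi: d(\pi_Q\xi,\pi_QR_P)\ge c\}$, for every domain $Q\ne P$ not orthogonal to $P$.
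\end{enumerate}
\end{lemma}

\begin{proof}
(1) holds because a chamber maps into an alcove.

(2) Let $h$ be such a half-space and $\beta$ its root, so that $\langle\beta,\delta_P\rangle\ne0$. A wall of $P$ separating two points of $h$ also separates two points of $R_P$, and so crosses the wall of $\beta$. The roots of $P$ form boundedly many classes modulo $\R\delta_P$, and $\langle\beta,\cdot\rangle$ is injective on each class. By (W1), there are boundedly many such walls.

(3) We first show that $\langle\delta_P,\delta_Q\rangle\ne0$. We may assume $P=W_J$. The vector $\delta_Q$ is a positive combination of positive roots $\beta_j$ whose reflections generate $Q$, and $\langle\delta_P,\beta_j\rangle\le0$. If all these products vanished, then the irreducible group $Q$ would lie in $P$ or in $P^\perp$. Both are excluded, since proper parabolic subgroups of $P$ are finite.

It follows that each class of roots of $P$ modulo $\R\delta_P$ contains at most one root orthogonal to $\delta_Q$. So boundedly many walls of $P$ separate points of $R_Q$, and $\pi_P(R_Q)$ is uniformly bounded. By symmetry, so is $\pi_Q(R_P)$. If $\pi_Q\xi$ is far enough from $\pi_Q(R_P)$, then $\xi$ lies in a half-space $h$ of a wall of $Q$ that is disjoint from $R_P$. As $h$ meets $R_Q$, item (2) puts $\pi_P\xi$ boundedly close to $\pi_P(R_Q)$.
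\end{proof}

\subsection{Curtains and chains}
A \emph{curtain} is an ordered pair $a=(a^-,a^+)$ of disjoint open convex subsets of $X$ of one of two kinds.
\begin{itemize}
\item A \emph{real} curtain consists of the two half-spaces of a wall.
\item A \emph{virtual} curtain of a domain $P$ is given by $a^-=\{u\circ\pi_P<0\}$ and $a^+=\{u\circ\pi_P>3c\}$, where $u\in U_P$.
\end{itemize}
The opposite $\bar a=(a^+,a^-)$ is again a curtain. A curtain \emph{belongs to} $P$ if it is a wall of $P$ or a virtual curtain of $P$. It is \emph{orthogonal to} $P$ if it is a wall of $P^\perp$ or a virtual curtain of a domain orthogonal to $P$.

Write $a<b$ if $a^+\cup b^-=X$. This is a strict partial order, it implies $a^-\subset b^-$ and $b^+\subset a^+$, and it is equivalent to $\bar b<\bar a$.

\begin{lemma}\label{l:tri}
Let $a$ be a curtain and $P$ a domain.
\begin{enumerate}
\item If $a$ belongs to $P$, then $\pi_P(a^\pm)$ are half-spaces. If $a$ is orthogonal to $P$, then $P$ preserves $a^\pm$, so neither $\pi_P(a^\pm)$ lies in a half-space. In all other cases, one of $\pi_P(a^\pm)$ has diameter at most $c$.
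\item If $a<b<a'$ and $a,a'$ belong to $P$, then so does $b$.
\end{enumerate}
\end{lemma}

\begin{proof}
Only the last sentence of (1) needs proof. For real $a$ it is Lemma~\ref{l:proj}(2). If $a$ is a virtual curtain of $Q$, then $\pi_Q(R_P)$ has diameter at most $c$, so one of $\pi_Q(a^\pm)$ is at distance at least $c$ from it. Apply Lemma~\ref{l:proj}(3). In (2), each of $\pi_P(b^\pm)$ contains a half-space and lies in a half-space, so (1) applies.
\end{proof}

A \emph{chain} is a sequence $a_1<\dots<a_k$ in which two consecutive members belong to a common domain only if both are virtual. It \emph{separates} $x$ from $y$ if $x\in a_1^-$ and $y\in a_k^+$. By Lemma~\ref{l:tri}(2), the condition on consecutive members holds for all pairs of members. In particular, subsequences of chains are chains.

\begin{lemma}[Gluing]\label{l:glue}
If $a_1<\dots<a_k$ and $b_1<\dots<b_l$ are chains and $a_k<b_1$, then their concatenation becomes a chain after at most one member is deleted.
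\end{lemma}

\begin{proof}
By symmetry, we may assume that $a_k$ and $b_1$ belong to a common domain and that $a_k$ is real. Delete $a_k$. If $a_{k-1}$ and $b_1$ belonged to a common domain, then so would $a_k$, contradicting the condition on $a_{k-1},a_k$.
\end{proof}

\begin{lemma}\label{l:nested}
For every $L$ there is $L'$ such that any real curtains $m_1<\dots<m_{L'}$ include either a chain of length $L$, or two curtains $m<m'$ of one domain $P$ with $d(\pi_Pm^-,\pi_Pm'^+)\ge L$.
\end{lemma}

\begin{proof}
Keep every $M$-th curtain, with $M$ large. If the result is not a chain, then by Lemma~\ref{l:tri}(2) some $M+1$ consecutive curtains $m_j$ belong to one domain $P$. They give distinct parallel walls of $\mathbb A_P$.
\end{proof}

Note also that two sets whose $\pi_P$-images have diameter at most $c$ and are far apart are separated by a long chain of virtual curtains of $P$.

For $x,y\in W$, let $d_0(x,y)$ be the greatest length of a chain separating $x$ from $y$, or $0$ if there is none. Given a chain separating $x$ from $z$ and a point $y$, let $i$ be the last index with $y\in a_i^+$, or $0$ if there is none. Then $y\in a_j^-$ for all $j\ge i+2$. Thus
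\[
d_0(x,z)\le d_0(x,y)+d_0(y,z)+1 .
\]
Adjacent chambers are separated by one wall and, by Lemma~\ref{l:proj}(1), by no virtual curtain. So $d_0$ is finite. Setting $d=d_0+1$ on pairs of distinct points defines a $\Gamma$-invariant integer-valued metric on $W$. Its balls are finite, by (W2) and Lemma~\ref{l:nested}. The group $\Gamma$ acts freely on $W$ with finitely many orbits. By Theorem~\ref{t:crit}, Theorem~\ref{t:frames} follows from the next two propositions.

\subsection{Finite type}
\begin{proposition}
The space $(W,d)$ has finite type.
\end{proposition}

\begin{proof}
Fix $o$ and $R$, and put $D(y,z)=d_0(o,y)+d_0(o,z)-d_0(y,z)$. We may ignore the finitely many $y$ with $d_0(o,y)<R+4$. For the others and for $z\ne o$, we have
\[
\min\{2(y|z)_o,R+1\}=\min\{D(y,z)+1,R+1\}.
\]
So it suffices to show that there are finitely many functions $\min\{D(y,\cdot),R+1\}$.

Suppose $D(y,z)\le R$. Let $a_1<\dots<a_k$ be a longest chain separating $y$ from $z$, and let $i$ be the last index with $o\in a_i^+$. Since $k-i-1\le d_0(o,z)$, we have
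\begin{equation}\label{e:i}
i\ge d_0(o,y)-R-1\ge3 .
\end{equation}
Gluing to $a_1<\dots<a_{i-2}$ then gives:
\begin{equation}\label{e:short}
\text{every chain $b_1<\dots<b_l$ with $a_{i-2}<b_1$ and $o\in b_l^+$ has $l\le R+4$.}
\end{equation}

\begin{claim}
The curtain $a_i$ lies in a finite set $\mathcal F$ depending only on $o$ and $R$.
\end{claim}

Choose $L$ large in terms of $R$ and $c$, and take $L'$ from Lemma~\ref{l:nested}. We first show that there are no real curtains $m_1<\dots<m_{L'}$ with $o\in m_{L'}^+$ in either of two situations:
\begin{enumerate}
\item[(a)] $a_i$ is real and $a_i<m_1$;
\item[(b)] $a_i$ is a virtual curtain of $Q$ and $R_Q\subset m_1^-$.
\end{enumerate}
In both cases $a_i^-\subset m_1^-$. In case (b) this holds because $\pi_Q(m_1^+)$ has diameter at most $c$ and $o\in a_i^+$. So $a_{i-1}<m_1$. By \eqref{e:short} and Lemma~\ref{l:nested}, two curtains $m<m'$ of the family belong to a domain $P$, with $d(\pi_Pm^-,\pi_Pm'^+)\ge L$. We now find $b\in\{a_{i-1},a_i\}$ such that $\pi_P(b^-)$ has diameter at most $c$.

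In case (a), one of $a_{i-1},a_i$ does not belong to $P$. Call it $b$. Since $b^-\subset m^-$ and $b^+\supset m^+$, Lemma~\ref{l:tri}(1) gives the bound.

In case (b), take $b=a_i$. We have $P\ne Q$, because $m$ does not separate $R_Q$. Also $b$ is not orthogonal to $P$, because $b^-\subset m^-$. The set $b^+$ contains $o\in m'^+$ and meets $R_Q\subset m^-$, so $\pi_P(b^+)$ has diameter at least $L>c$. Again Lemma~\ref{l:tri}(1) gives the bound.

As $b^-\subset m^-$ and $o\in m'^+$, a long chain of virtual curtains of $P$ separates $b^-$ from $o$. This contradicts \eqref{e:short}, so (a) and (b) are impossible.

By (W2), there are thus finitely many possibilities for a real $a_i$. If $a_i$ is a virtual curtain of $Q$, then (W2) bounds the number of walls separating $o$ from $R_Q$. This number is the word distance from $o$ to $R_Q$, so there are finitely many possible $Q$. The function $u\in U_Q$ defining $a_i$ satisfies $u(\pi_Qo)>3c$, and \eqref{e:short} bounds this value from above. The claim follows.

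We may assume $o\in a^+$ for all $a\in\mathcal F$. Let $n(y,a)$ be the greatest length of a chain ending with $a$ whose first member has $y$ on its negative side, or $-\infty$ if there is none. Then $n(y,a)\le d_0(o,y)$. So there are finitely many functions on $\mathcal F$ of the form
\[
\nu_y(a)=\max\{n(y,a)-d_0(o,y),\,-R-2\}.
\]
Suppose $\nu_y=\nu_{y'}$ and $D(y,z)\le R$, and keep the notation above. By \eqref{e:i}, we have $n(y',a_i)\ge d_0(o,y')-d_0(o,y)+i$. A chain ending with $a_i$ remains a chain when continued by $a_{i+1},\dots,a_k$. Hence $D(y',z)\le D(y,z)$. By symmetry, $\min\{D(y,\cdot),R+1\}$ depends only on $\nu_y$.
\end{proof}

\subsection{Coarse hyperconvexity}
\begin{proposition}
The space $(W,d)$ is coarsely hyperconvex.
\end{proposition}

\begin{proof}
Let $x_j\in W$ and $r_j\ge0$ satisfy $d(x_i,x_j)\le r_i+r_j$. Call a curtain \emph{$t$-deep} if, for some $j$, it is the last member of a chain of length at least $r_j+t$ whose first member has $x_j$ on its negative side. If $a$ and $b$ are $1$-deep, then $a<\bar b$ is impossible. Otherwise gluing would separate some $x_i$ from some $x_j$ by a chain of length at least $r_i+r_j+1$.

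\begin{claim}
For each $k$ there is $t_k\ge1$, independent of the points and radii, such that any $t_k$-deep curtains $a_1,\dots,a_k$ satisfy $\bigcap_j a_j^-\ne\emptyset$.
\end{claim}

Take $t_1=1$ and $t_k=t_{k-1}+L$, where $L=2N+k+4$. Each $a_j$ is the last member of a chain $\mathfrak c_j$ of $L$ curtains that are $t_{k-1}$-deep. Consider $a\in\mathfrak c_i$ and $b\in\mathfrak c_j$ with $i\ne j$, and put $Y=\bigcap_{l\ne i,j}a_l^-$. By induction, $Y$ meets both $a^-$ and $b^-$.

If $a<b$ or $b<a$, then $Y$ meets $a^-\cap b^-$ and we are done. If $\bar a<b$, then the open sets $a^-,b^-$ cover the connected set $Y$, with the same conclusion. We may therefore assume that none of $a<b$, $b<a$, $\bar a<b$, $a<\bar b$ holds, for any such $a,b$. Discard the first and last member of each chain. For members $a,b$ of different chains, all four sets $a^\pm\cap b^\pm$ are now non-empty. For example, a point outside $a'^+\cup b'^-$, where $a'$ precedes $a$ and $b'$ follows $b$, lies in $a^-\cap b^+$.

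We choose one member $b_j$ of each $\mathfrak c_j$. If $\mathfrak c_j$ contains a virtual curtain, let $b_j$ be one, and let $P_j$ be its domain. Both sides of any member of another chain meet both $b_j^-$ and $b_j^+$. Their $\pi_{P_j}$-images have diameter greater than $c$, so by Lemma~\ref{l:tri}(1) this member belongs to $P_j$ or is orthogonal to it.

If $\mathfrak c_j$ is entirely real, then each domain contains at most one of its members. So we can choose $b_j$ orthogonal to all the $P_i$, and not among the $N$ outermost members at either end. By (W3), the reflections in the chosen real curtains commute. The domains $P_i$ are pairwise equal or orthogonal. Chosen virtual curtains of the same domain use different coordinates, since their four quadrants are non-empty.

The reflection in a real $b_j$ thus exchanges its sides and preserves all the other chosen curtains. A domain $P_i$ preserves every chosen curtain not belonging to it, and the negative sides of those belonging to it meet in the preimage of an orthant of $\mathbb A_{P_i}$. Starting from any element of $W$, apply some of these reflections and one translation from each of the distinct domains $P_i$. We reach a point of $\bigcap b_j^-\subset\bigcap a_j^-$. This proves the claim.

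Put $t=t_{|S|+1}$. By Helly's theorem for convex subsets of $V^*$, the negative sides of any finitely many $t$-deep curtains have a common point.

Suppose that no $w\in W$ satisfies $d_0(x_j,w)<r_j+t$ for all $j$. Whenever $d_0(x_j,w)\ge r_j+t$, there is a $t$-deep curtain $a$ with $x_j\in a^-$ and $w\in a^+$. By Lemma~\ref{l:proj}(1), the set $a^-$ misses the chamber of $w$. Fix $j_0$, and let $Z$ be the finite set $\{w:d_0(x_{j_0},w)<r_{j_0}+t\}$.

For each chamber $w\notin Z$ adjacent to $Z$, choose such a curtain using $j_0$. The intersection of their negative sides is open, convex and contains $x_{j_0}$. Generic segments in it give galleries that cannot leave $Z$, so it is covered by the chambers of $Z$. Now add, for each $w\in Z$, a $t$-deep curtain whose negative side misses the chamber of $w$. The resulting finite family of negative sides has empty intersection, a contradiction.
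\end{proof}

\subsection{Proof of Theorem~\ref{t:cox}}
\emph{Sufficiency in (1).} In their standard coordinates, the groups $\widetilde B_n$, $\widetilde C_n$, $\widetilde D_n$ and $\widetilde A_3=\widetilde D_3$ act by signed permutations followed by integer translations. So each domain $P$ preserves a frame. The normalizer of $P$ acts on $\mathbb A_P$ through $P$, so frames can be chosen $W$-equivariantly. Apply Theorem~\ref{t:frames}.

\smallskip
\emph{Proof of (2).} Let $\mathcal O$ be the ring generated by the algebraic integers $2\langle\alpha_s,\alpha_t\rangle$. The finitely generated abelian group $\Lambda=\bigoplus_s\mathcal O\alpha_s$ is $W$-invariant. Let $\Gamma$ be the kernel of the action on $\Lambda/3\Lambda$.

Suppose that $\gamma\in\Gamma$ normalizes a domain $W_J$. The image of $\Lambda\cap V_J$ in $V_J/\R\delta_J$ is free abelian. On it, $\gamma$ has finite order and is trivial modulo $3$, so it is trivial by Minkowski's lemma. Thus $\gamma$ acts on $\mathbb A_{W_J}$ as a translation of $W_J$. Since $\Gamma$ is normal, the same holds for all domains. For one domain $P$ in each $\Gamma$-orbit, choose coordinates in which the translations of $P$ are integral. Transport these frames by $\Gamma$ and apply Theorem~\ref{t:frames}.

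\smallskip
\emph{Necessity in (1).} Suppose that $W$ is Helly. Let $P=W_J$ be a domain and let $A\cong\Z^n$ be its translation subgroup. Choose a maximal spherical subset $T\subset J^\perp$, and let $\Omega$ be the union of $T$ and a basis of $A$.

The parabolic closure of $A$ is $P$, so the centralizer of $A$ is $A\times P^\perp$. The group $W_T$ fixes a single point of the Davis complex of $P^\perp$, so its centralizer in $P^\perp$ is finite. Hence $A$ has finite index in the centralizer of $\Omega$.

Since $\Omega$ commutes with $A$, the flat $A_\R\subset E$ lies in some $E_D$. By Lemma~\ref{l:disp}(1), it is coarsely dense in $E_D$. By Lemma~\ref{l:disp}(2), any finitely many pairwise intersecting balls of $A_\R$ have a common point after their radii are increased by a fixed constant. Rescaling and compactness remove the constant. By Nachbin's theorem \cite{Nac}, $(A_\R,\tau)$ is isometric to $\ell_\infty^n$.

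The finite Weyl group of $P$ preserves $\tau$. It is therefore an irreducible group of signed permutations of $n$ coordinates generated by reflections. Such a group has type $B_n$ or $D_n$, where $D_3=A_3$. So $P$ has one of the listed types. \qed

\section{Flats in Helly groups}\label{s:flats}

In this section $\Gamma$ acts geometrically on a Helly graph $G$, and we assume that \emph{$G$ contains no isometric copy of $(\Z^{n+1},\ell_\infty)$}, where $n\ge2$.

Call an $m$-dimensional normed space \emph{cubical} if it is isometric to $\ell_\infty^m$, that is, if its dual ball is a cross-polytope with vertices $\pm x_1,\dots,\pm x_m$. We call the $x_i$ its \emph{coordinates}. The vectors $\pm e_i$, where $(e_i)$ is the dual basis, are its \emph{axes}.

\begin{lemma}\label{l:top}
If $A\le\Gamma$ is isomorphic to $\Z^n$, then $(A_\R,\tau)$ is cubical.
\end{lemma}

\begin{proof}
Otherwise the dual ball has more than $n$ pairs of extreme points. By Straszewicz's theorem, it has $n+1$ pairs of exposed points. Vectors $z_0,\dots,z_n$ exposing one point from each pair satisfy
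\[
\tau(z_i\pm z_j)<\tau(z_i)+\tau(z_j)\qquad(i\ne j).
\]
After perturbing and rescaling, we may assume that the $z_i$ lie in $A$ and that the gaps in these inequalities are as large as we wish.

Fix $r$. Put $p_i^\pm=z_i^{\pm1}o$ and $s_i=d(p_i^+,p_i^-)$. For $t\in\{-r,\dots,r\}^{n+1}$, set
\[
f_t(p_i^+)=\lceil s_i/2\rceil-t_i,\qquad f_t(p_i^-)=\lfloor s_i/2\rfloor+t_i .
\]
By \eqref{e:flat}, we have $f_t(p)+f_t(q)\ge d(p,q)$ for any two of these points. Using the Helly property, choose vertices $v_t$ one after another so that $d(v_t,p)\le f_t(p)$ for all $p$, and $d(v_t,v_{t'})\le\|t-t'\|_\infty$ for all earlier $t'$. The relevant balls pairwise intersect because $|f_t-f_{t'}|\le\|t-t'\|_\infty$.

Since $f_t(p_i^+)+f_t(p_i^-)=s_i$, we get $d(v_t,p_i^\pm)=f_t(p_i^\pm)$. So $t\mapsto v_t$ is an isometric embedding. Letting $r\to\infty$, cocompactness and local finiteness yield an isometric copy of $\Z^{n+1}$, a contradiction.
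\end{proof}

\begin{proposition}\label{p:branch}
Let $A\cong\Z^{n-1}$ be a subgroup of $\Gamma$. Suppose that its centralizer has a finite index subgroup $C=A\times F$, where $F$ is a non-abelian free group of finite rank. For $g\in C\setminus A$, consider the cubical space $V_g=A_\R\oplus\R g$.
\begin{enumerate}
\item In the coordinates of $V_g$, the hyperplane $A_\R$ has an equation $x_i=0$ or $x_i=\pm x_j$.
\item The set of axes of $V_g$ that lie in $A_\R$ does not depend on $g$.
\item If $e$ is such an axis, then $\chi_e(g)=\lim_{t\downarrow0}(\tau(e+tg)-1)/t$ is a homomorphism on a finite index subgroup of $C$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\cB$ be the dual ball of $A_\R$. For $\lambda\in\cB$ and $g\in C$, put
\[
\varphi_\lambda(g)=\inf_{a\in A}\bigl(d(o,ago)-\lambda(a)\bigr),\qquad h_g(\lambda)=\inf_{v\in A_\R}\bigl(\tau(g+v)-\lambda(v)\bigr).
\]
The function $\varphi_\lambda$ is subadditive, $|\varphi_\lambda(g)|\le d(o,go)$, and $\varphi_\lambda(ag)=\lambda(a)+\varphi_\lambda(g)$ for $a\in A$. Moreover,
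\[
h_g(\lambda)=\lim_k\varphi_\lambda(g^k)/k .
\]
Here $\le$ follows from $\tau(\gamma)\le d(o,\gamma o)$, and $\ge$ follows by testing with rational $v$. In particular, $h_g$ depends only on the conjugacy class of $g$. It is concave, and $h_{g^{-1}}(\lambda)=h_g(-\lambda)$.

For a function $h$ on $\cB$, write
\[
\mathcal K(h)=\{(\lambda,t):\lambda\in\cB,\ -h(-\lambda)\le t\le h(\lambda)\}.
\]
By the Hahn--Banach theorem, $\mathcal K(h_g)$ is the dual ball of $V_g$. By Lemma~\ref{l:top}, it is a cross-polytope. Fix a basis of $F$.

\smallskip
\emph{Step 1: if $g,g'\in F$ and the product $gg'$ is reduced, then $\varphi_\lambda(gg')=\varphi_\lambda(g)+\varphi_\lambda(g')+O(1)$, uniformly in $g,g',\lambda$.}

Let $\Omega$ be a basis of $A$, and choose $D$ with $Co\subset E_D$. Let $a\in A$. Repeated use of Lemma~\ref{l:disp}(2) joins $o$ to $agg'o$ by a geodesic sequence in $E_D$ with steps of length one. By Lemma~\ref{l:disp}(1), this sequence is shadowed by a sequence in $C$ with bounded steps. The projection of the latter to $F$ runs from $1$ to $gg'$, so it passes boundedly close to $g$. Thus the geodesic passes boundedly close to $bgo$ for some $b\in A$, and
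\[
d(o,agg'o)\ge d(o,bgo)+d(o,ab^{-1}g'o)-O(1).
\]
Together with subadditivity, this proves Step~1. Applying it to powers gives
\begin{equation}\label{e:cyc}
h_g(\lambda)=\varphi_\lambda(g)+O(1)\quad\text{uniformly over cyclically reduced }g\in F .
\end{equation}

\smallskip
\emph{Step 2: if $g_1,\dots,g_m\in F\setminus\{1\}$, then $\mathcal K(h_{g_1}+\dots+h_{g_m})$ is a cross-polytope.}

We may assume that the $g_i$ are cyclically reduced. Choose letters $s_i$ so that the words $w_k=g_1^ks_1\cdots g_m^ks_m$ are cyclically reduced. By Step~1 and \eqref{e:cyc}, the functions $h_{w_k}/k$ converge uniformly to $\sum h_{g_i}$. So our body is a limit of cross-polytopes, and has at most $2n$ vertices. It is centrally symmetric with non-empty interior, so it is a cross-polytope.

\smallskip
\emph{Step 3: proof of (1) and (2).}

It suffices to consider $g\in F\setminus\{1\}$. Put $H_g(\lambda)=h_g(\lambda)+h_g(-\lambda)$. By Step~2, $\mathcal K(H_g)$ is a cross-polytope, and it is invariant under the reflection $(\lambda,t)\mapsto(\lambda,-t)$. A reflection preserving a cross-polytope either negates one pair of opposite vertices or exchanges two such pairs, and it fixes the remaining vertices.

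In both cases the projection $\cB$ is a cross-polytope, say with vertices $\pm\ell_1,\dots,\pm\ell_{n-1}$. In the first case the vertices of $\mathcal K(H_g)$ are the $(\pm\ell_i,0)$ and $(0,\pm\kappa)$. In the second they are $(\pm\ell_j,\pm\kappa)$ for one index $j$, and $(\pm\ell_i,0)$ for $i\ne j$. Hence
\begin{equation}\label{e:H}
H_g\Bigl(\sum\lambda_i\ell_i\Bigr)=\kappa\Bigl(1-\sum_{i\in I}|\lambda_i|\Bigr),
\end{equation}
where $\kappa>0$ and $I$ omits at most one index. By Step~2, the same argument shows that $H_g+H_{g'}$ has this form too. Comparing coefficients, we see that $I$ does not depend on $g$.

For $i\in I$, the polytope $\mathcal K(h_g)$ has exactly one point over $\ell_i$, and this point is a vertex. If $j\notin I$, then it has two vertices over $\ell_j$. These are two coordinates of $V_g$ that agree on $A_\R$, which gives (1).

Suppose instead that $I$ omits no index. The concave functions $h_g(\lambda)$ and $h_g(-\lambda)$ have a sum that is affine on each orthant of $\cB$, so each of them is affine there. Thus the last pair of vertices of $\mathcal K(h_g)$ lies over $0$. It is a coordinate vanishing on $A_\R$, which again gives (1).

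In both cases, the axes of $V_g$ in $A_\R$ are the $\pm e_i$ with $i\in I$, where $(e_i)$ is the basis dual to $(\ell_i)$. This proves (2).

\smallskip
\emph{Step 4: proof of (3).}

Changing signs if necessary, let $e=e_i$ with $i\in I$. Put $\lambda=\ell_i$ and $\varphi=\varphi_\lambda$. The coordinate of $V_g$ dual to $e$ is $(\lambda,h_g(\lambda))$, so $\chi_e(g)=h_g(\lambda)$.

We have $H_g(\lambda)=0$ for all $g\in F$. Any reduced word becomes cyclically reduced when a suitable letter is appended. So \eqref{e:cyc} shows that $\varphi(g)+\varphi(g^{-1})$ is bounded on $F$, and hence on $C$. By subadditivity, $\varphi$ is a quasimorphism on $C$.

Choose $z\in A$ interior to the cone $\{\tau=\lambda\}$. For each $a\in A$ and all large $k$, we have $\tau(z^ka^{-1})=k\tau(z)-\lambda(a)$. Take $a$ nearly optimal in the definition of $\varphi(g)$ and use \eqref{e:flat}. For each $g\in C$ and all large $k$, we obtain
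\[
\varphi(g)\le d(o,z^kgo)-k\tau(z)\le\varphi(g)+K_A+1 .
\]
Since $\varphi$ is a quasimorphism, there is an integer $R$ such that, for each pair $g,g'\in C$,
\begin{equation}\label{e:gromov}
(z^{-k}go\,|\,z^kg'o)_o\le R\quad\text{for all large }k .
\end{equation}

Fix a non-principal ultrafilter $\omega$ and put $\psi(g)=\lim_\omega(d(o,z^{2k}go)-2k\tau(z))$. Then $\psi-\varphi$ is bounded. Since $z$ is central in $C$, there are functions $\alpha,\beta$ on $C$ such that
\[
\psi(g^{-1}g')=\alpha(g)+\beta(g')-2\lim_\omega(z^{-k}go\,|\,z^kg'o)_o .
\]
By Proposition~\ref{p:type}, the vertices $y$ of $G$ fall into finitely many classes according to the function $\min\{(y|\cdot)_o,R\}$. By \eqref{e:gromov}, the last term above depends on $g$ only through the class containing $\omega$-almost all of the vertices $z^{-k}go$. So $\psi$ has finitely many left translates modulo constants.

There is therefore a finite index subgroup $C_0\le C$ such that $\psi(g\,\cdot)-\psi$ is a constant $\chi(g)$ for each $g\in C_0$. The map $\chi$ is a homomorphism at bounded distance from $\varphi$. Thus $\chi(g)=\lim_k\varphi(g^k)/k=\chi_e(g)$.
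\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:amalgam}]
Let $\Delta$ be the Coxeter group of type $\widetilde C_2$, and let $z\in\Delta$ be a primitive translation parallel to no wall. Identify $z$ with a primitive element of $\Z^2$, and put $\Gamma=\Delta*_{\langle z\rangle}\Z^2$. Both factors are Helly. Suppose that $\Gamma$ is Helly.

The bound $\operatorname{asdim}(A*_CB)\le\max\{\operatorname{asdim}A,\operatorname{asdim}B,\operatorname{asdim}C+1\}$ of \cite{Dra} gives $\operatorname{asdim}\Gamma\le2$. So the standing assumption holds with $n=2$. The action on the Bass--Serre tree shows that the normalizer of $\langle z\rangle$ is $N_\Delta(\langle z\rangle)*_{\langle z\rangle}\Z^2$. Its quotient by $\langle z\rangle$ is $D_\infty*\Z$, so Proposition~\ref{p:branch} applies to $A=\langle z\rangle$.

Hence the unit ball of $\tau$ in the translation plane of $\Delta$ is a square, and $\R z$ is one of its four lines of symmetry. The point group of $\Delta$ has order $8$ and preserves this square, so these four lines are the wall directions. This contradicts the choice of $z$.
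\end{proof}

\section{Mapping class groups}\label{s:mcg}

Let $\Sigma=\Sigma_{g,p}$ with $g\ge2$, and put $n=3g-3+p$. Suppose that a finite index subgroup $\Gamma\le\Mod(\Sigma)$ acts geometrically on a Helly graph. By Behrstock and Minsky \cite{BM}, $\Z^{n+1}$ does not embed quasi-isometrically in $\Mod(\Sigma)$, so Section~\ref{s:flats} applies. Extend $\tau$ to $\Mod(\Sigma)$ by $\tau(\gamma)=\tau(\gamma^m)/m$, where $\gamma^m\in\Gamma$. We use standard facts about curves and Dehn twists from \cite{FM}.

\subsection{Axes of twist flats}
For a multicurve $\sigma$, let $V_\sigma$ be the real vector space with basis the Dehn twists $T_c$, $c\in\sigma$, normed by $\tau$. The \emph{support} of a vector is the set of curves with non-zero coefficient. For a pants decomposition $\Pi$, the space $V_\Pi$ is cubical by Lemma~\ref{l:top}.

Let $M_\sigma$ be the group generated by the twists about all curves not crossing $\sigma$. Suppose that $\sigma$ has $n-1$ curves. Then $M_\sigma$ has finite index in the stabilizer of $\sigma$, and it is a central extension of a non-elementary virtually free group by the twist group $\Z^\sigma$. So Proposition~\ref{p:branch} applies to $A=\Gamma\cap\Z^\sigma$, with $C$ of finite index in $M_\sigma$.

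\begin{lemma}\label{l:axes}
Let $\Pi$ be a pants decomposition.
\begin{enumerate}
\item For $c\in\Pi$, the coefficient of $T_c$ is a linear form on $V_\Pi$ proportional to some $x_i$ or some $x_i\pm x_j$. Moreover, $x_i(T_c)\in\{0,\pm\tau(T_c)\}$ for every coordinate $x_i$.
\item If no axis of $V_\Pi$ is supported on a single curve, then every axis is supported on exactly two curves, and every curve of $\Pi$ lies in the support of exactly two pairs $\pm e$ of axes.
\item An axis $e$ of $V_\Pi$ is an axis of $V_{\Pi'}$ for every pants decomposition $\Pi'\supset\supp e$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first assertion of (1) is Proposition~\ref{p:branch}(1) for $\sigma=\Pi\setminus\{c\}$. The line $\R T_c$ is cut out by the forms of the other curves. A line defined by equations $x_i=0$ and $x_i=\pm x_j$ is spanned by a vector with entries in $\{0,\pm1\}$, which gives the second assertion.

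By (1), each of the $n$ curves lies in the support of at most two of the $n$ pairs of axes. Counting incidences gives (2).

The pants graph of the complement of $\supp e$ is connected \cite{HT}. So for (3) we may assume that $\Pi$ and $\Pi'$ share $n-1$ curves, including $\supp e$. This case is Proposition~\ref{p:branch}(2).
\end{proof}

By (3), we may speak of axes without naming $\Pi$. For disjoint curves $c,d$, let $\mu(c,d)$ be the number of pairs of axes with support $\{c,d\}$. Under the hypothesis of (2), we have
\begin{equation}\label{e:count}
\sum_{d\in\Pi\setminus\{c\}}\mu(c,d)=2\qquad(c\in\Pi).
\end{equation}

Fix an axis $e$ and put $M_e=M_{\supp e}$. The formula in Proposition~\ref{p:branch}(3) defines a function $\chi_e$ on $M_e$. It satisfies $\chi_e(\gamma^m)=m\chi_e(\gamma)$ for $m>0$, and it is invariant under conjugation by $\Gamma\cap M_e$. On the twists of any $\Pi\supset\supp e$, it agrees with the coordinate of $V_\Pi$ dual to $e$.

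Let $\bar\chi_e(\gamma)$ be the average of $\chi_e(k\gamma k^{-1})$ over representatives $k$ of $(\Gamma\cap M_e)\backslash M_e$. This is a class function on $M_e$. It agrees with $\chi_e$ on the twists about $\supp e$, and it equals $\chi_e$ if $\Gamma=\Mod(\Sigma)$.

\begin{lemma}\label{l:hom}
If $\sigma\supset\supp e$ has $n-1$ curves, then $\bar\chi_e$ is a homomorphism on $M_\sigma$.
\end{lemma}

\begin{proof}
Apply Proposition~\ref{p:branch}(3) to the multicurves $k\sigma$ occurring in the average. It shows that $\bar\chi_e$ restricts to a homomorphism on some finite index subgroup $M_0\le M_\sigma$. The transfer of this restriction to $M_\sigma$ is a homomorphism. Its value at $\gamma$ has the form $\sum_t\bar\chi_e(t^{-1}\gamma^{m_t}t)$, where $\sum_t m_t=[M_\sigma:M_0]$. This value equals $[M_\sigma:M_0]\,\bar\chi_e(\gamma)$.
\end{proof}

Consequently, $\bar\chi_e$ is additive on the lantern relation of every four-holed sphere in the complement of $\supp e$. It is also additive on the relation $(T_aT_b)^6=T_d$ of every one-holed torus there, where $d$ is the boundary and $a,b$ intersect once.

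\subsection{Proof of Theorem~\ref{t:mcg} for $g\ge3$}
Suppose that an axis $e$ is supported on one curve $c$. Then $\bar\chi_e(T_c)=\pm\tau(T_c)\ne0$. Some component $Z$ of $\Sigma\setminus c$ has genus at least $2$. It contains a four-holed sphere with boundary $c,b_1,b_2,b_3$ whose complement in $Z$ is connected. In its lantern relation
\[
T_cT_{b_1}T_{b_2}T_{b_3}=T_{a_1}T_{a_2}T_{a_3},
\]
the six curves $a_i,b_i$ are non-separating in $Z$. Their twists are conjugate in $M_e$, so $\bar\chi_e(T_c)=0$, a contradiction. Hence \eqref{e:count} holds for every pants decomposition.

Fix a non-separating curve $c$. Let $d,d'$ be curves in $\Sigma\setminus c$ that intersect once. They complete a common multicurve $\sigma\ni c$ to two pants decompositions, so \eqref{e:count} gives $\mu(c,d)=\mu(c,d')$. Any two non-separating curves of $\Sigma\setminus c$ are joined by a sequence in which consecutive curves intersect once. Thus $\mu(c,\cdot)$ takes one value $\mu$ on all such curves.

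The surface $\Sigma\setminus c$ has a pants decomposition consisting of non-separating curves. For it, \eqref{e:count} becomes $(n-1)\mu=2$. This is impossible, since $n\ge6$. \qed

\subsection{Proof of Theorem~\ref{t:mcg} for $g=2$}
Now $\Gamma=\Mod(\Sigma)$, so the set of axes is invariant under all mapping classes, and $\bar\chi_e=\chi_e$. Let $\tau_0$ be the value of $\tau$ on non-separating twists.

Suppose that an axis $e$ is supported on one non-separating curve $c$. The surface $Z=\Sigma\setminus c$ has genus one. Let $t$ be the value of $\chi_e$ on twists about non-separating curves of $Z$. Let $d$ surround two holes $\partial_1,\partial_2$ of $Z$, where the twist about a puncture is trivial. A lantern containing $\partial_1,\partial_2,d$, whose other four curves are non-separating, gives
\[
\chi_e(T_d)=\chi_e(T_{\partial_1})+\chi_e(T_{\partial_2}).
\]
Merging the holes one at a time, we reach the boundary $d$ of a one-holed torus. Then $12t=\chi_e(T_d)=2\chi_e(T_c)=\pm2\tau_0$. But $t\in\{0,\pm\tau_0\}$ by Lemma~\ref{l:axes}(1), a contradiction.

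So \eqref{e:count} holds for pants decompositions made of non-separating curves. By symmetry, $\mu(c,\cdot)$ takes one value $\mu$ on the non-separating curves of $\Sigma\setminus c$. As before, $(n-1)\mu=2$. Since $n=3+p$, this forces $p=0$ and $\mu=1$.

Let $\Pi=\{a,b,c\}$ consist of non-separating curves. Its stabilizer permutes these curves arbitrarily, and each pair of them supports one pair of axes. So these axes are proportional to $T_a+\epsilon T_b$, $T_b+\epsilon T_c$, $T_c+\epsilon T_a$ for one sign $\epsilon$. Linear independence forces $\epsilon=1$. If $e$ is the axis that is a positive multiple of $T_a+T_b$, then
\[
\chi_e(T_a)=\chi_e(T_b)=\tau_0,\qquad\chi_e(T_c)=-\tau_0 .
\]
The lantern relation in $\Sigma\setminus(a\cup b)$ has boundary curves $a,a,b,b$. Its interior curves are $c$, another non-separating curve $c'$, and a separating curve $m$. The same computation gives $\chi_e(T_{c'})=-\tau_0$. Therefore $\chi_e(T_m)=6\tau_0$, and $\tau(T_m)=6\tau_0$ by Lemma~\ref{l:axes}(1).

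Consider finally $\Pi'=\{a,m,b\}$. The vector $e$ is an axis of $V_{\Pi'}$ whose dual coordinate does not vanish on $T_m$. So no axis is supported on $m$ alone, and Lemma~\ref{l:axes}(2) applies to $\Pi'$. After exchanging $a$ and $b$ if necessary, there is an axis $e'$ with support $\{a,m\}$.

The one-holed torus containing $b$ gives $\chi_{e'}(T_m)=12\chi_{e'}(T_b)$. Since $|\chi_{e'}(T_m)|\in\{0,6\tau_0\}$ and $|\chi_{e'}(T_b)|\in\{0,\tau_0\}$, both values vanish. The coordinate dual to $e'$ is then proportional to the coefficient of $T_a$. So $a$ lies in the support of only one pair of axes, contradicting Lemma~\ref{l:axes}(2). \qed

\section{Final remarks and questions}\label{s:final}

Theorem~\ref{t:cox} completes the Coxeter case of \cite[Problem~9.1]{CCGHO}. Theorem~\ref{t:mcg} settles the mapping class group case in genus at least three, but it does not classify all surfaces. The argument in genus two uses invariance under the whole group, and we have not treated punctured spheres or tori.

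\begin{problem}
Which mapping class groups in genus at most two are virtually Helly? In particular, is the mapping class group of the closed surface of genus two virtually Helly? Which mapping class groups of punctured spheres and tori are Helly?
\end{problem}

The homomorphisms in Proposition~\ref{p:branch}(3) come from the local finiteness of the graph. Our proof therefore does not decide the following.

\begin{problem}
Does the mapping class group of a surface of genus at least three act geometrically on a proper injective metric space?
\end{problem}

\end{document}
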